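\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Time-Periodic Bifurcation Occurs in the\\ Navier--Stokes Flow Past a Yawed Cylinder\\ of Arbitrary Cross-Section}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that time-periodic bifurcation does occur in the flow of a Navier--Stokes liquid past a fixed infinite cylinder set obliquely in a uniform stream. The cross-section is arbitrary, the circle included. The liquid adheres to the wall, there is no body force, and nothing is assumed about the spectrum. If the stream has a small component normal to the axis and its axial component is increased, the steady flow becomes unstable, and an analytic branch of waves travelling along the cylinder bifurcates from it. This happens at arbitrarily small Reynolds numbers. The main step is a proof that the Oseen wake of a line force is unstable. No numerical computation is used.
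\end{abstract}

\section{Introduction}

A uniform, steady stream that meets a fixed body may respond by oscillating. The standard example is the wake of a long cylinder, and the accepted explanation is a Hopf bifurcation from the steady flow.

In bounded regions this explanation was made into a theory by Iudovich \cite{Iu}, Joseph \& Sattinger \cite{JS} and Iooss \cite{Io}. Flow past a body is harder, because the essential spectrum of the linearized operator reaches the origin. That difficulty was overcome in three dimensions by Babenko \cite{Ba} and Sazonov \cite{Sa}. Galdi \cite{G1,G2} then found a simpler method, which also covers plane flow: the average of the solution and its oscillating part are sought in different function spaces.

These theorems on flow past a body are conditional. They \emph{assume} that a simple, non-resonant pair of eigenvalues crosses the imaginary axis with non-zero speed. Unconditional results are available in other settings, such as shear flows (see \cite{BDG} and its references) and, with computer assistance, flows driven by a body force in a box or a torus \cite{AK,BBLV,Ca}. For a fixed body in a uniform stream we know of no published proof that an eigenvalue ever crosses, or that a non-steady periodic flow exists.

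The objective of this paper is to give such a proof for an infinite cylinder of \emph{any} smooth cross-section, when the stream is oblique to its axis. Fix the normal component of the stream so that its Reynolds number, $2\ep$, is small, and increase the axial component. We show in Theorem \ref{main} that the steady flow becomes unstable when the total Reynolds number is of order $\ep|\log\ep|$. At the threshold there bifurcates an analytic family of flows which are periodic along the axis, periodic in time, and not steady. In particular, there is no Reynolds number below which the flow past a cylinder is stable for all directions of the stream. Vortex shedding in nearly axial flow has been observed and computed, at much larger Reynolds numbers, in \cite{De,Wo}.

We start from the classical independence principle for yawed cylinders \cite{Se}: the steady flow consists of a plane flow and an axial velocity transported by it. Hence the axial speed may be large while the plane flow remains in the perturbative regime of Finn \& Smith \cite{FS}. As $\ep\to0$, the axial profile tends to the Oseen wake $e^{x_1}K_0(|x|)$, whatever the cross-section. Everything thus depends on the instability of this one profile. Since it is sheared in two directions, the inflection-point criteria do not apply.

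For long waves, the wake acts on the outer flow as a thin sheet, as in the planar theory of Drazin \& Howard \cite{DH}. The problem for the sheet is self-adjoint, but we show in Section 3 that it has \emph{resonances}. In Section 4 we prove that these produce true unstable eigenvalues of the wake. We use the complex scaling of Aguilar \& Combes \cite{AC}, applied to one parabolic coordinate only. In Section 5 we return to the cylinder and construct the periodic flows. There we combine Galdi's splitting with a topological argument of Ize \cite{Iz}, which needs neither simplicity nor non-resonance.

We stress that the stream in our theorem is nearly axial. Plane vortex shedding in a stream normal to the axis remains an open problem.

\section{Notation}

Points of $\R^3$ are written $(x,z)$, with $x=(x_1,x_2)$ and $r=|x|$. We denote by $B_r$ the disc of radius $r$ about the origin, and by $v_h$ the first two components of a vector $v$. The norm of $L^q$ is $\|\cdot\|_q$, the weak Lebesgue space is $L^{q,\infty}$, and ${\rm P}$ is the Helmholtz projection in $\R^2$. We write $A\lesssim B$ if $A\le CB$ with an inessential constant, and $A\asymp B$ if also $B\lesssim A$.

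With $K_0$ the modified Bessel function, we set
\[
W:=\pi^{-1/2}e^{x_1}K_0(r),\qquad \Gamma:=W/(2\sqrt\pi).
\]
Thus $\Gamma$ is the fundamental solution of $2\partial_1-\Delta$. We have $|\nabla W|\lesssim r^{-1}e^{-(r-x_1)/2}$, $W\in L^{3,\infty}\cap L^4$ and $\nabla W\in L^{3/2,\infty}$.

Points of the quadrant $Q:=(0,\infty)^2$ are written $(a,b)$, with $\rho:=(a^2+b^2)^{1/2}$. For an angle $\varphi$ and $k>0$ we put
\[
\omega:=e^{i\varphi},\qquad \mathfrak a_k(p,q):=\omega^{-1}p_aq_a+\omega\,p_bq_b+k^2\omega(\omega^2a^2+b^2)\,pq .
\]
If $0\le\varphi<\pi/4$, then
\begin{equation}\label{bulk}
\Re\big[e^{-i\varphi}\mathfrak a_k(p,\bar p)\big]\ge\cos(2\varphi)\,\big(|\nabla p|^2+k^2\rho^2|p|^2\big).
\end{equation}

Finally, $IF(s):=\pi^{-1/2}\int_0^sF(s')(s-s')^{-1/2}ds'$ is the Abel integral, so that $I^2F=\int_0^sF$.

\section{Resonances of a Thin Wake}

Let us first explain the problem studied in this section. The pressure of an inviscid disturbance of the axial flow $W$, with wave number $k$ and wave speed $c$, obeys the Rayleigh equation (see \cite{Ho})
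\begin{equation}\label{ray}
\Div(S\nabla p)=k^2Sp,\qquad S:=(1-W/c)^{-2}.
\end{equation}
In the parabolic coordinates $x_1+ix_2=(\xi+i\eta)^2/2$ we have $W\approx e^{-\eta^2}/\xi$ far downstream. For small $c$, the wake is therefore a thin layer in which $S$ is small. Formally it may be replaced by the condition $p_\eta={\rm const}\cdot c^2\xi^2p$ at $\eta=0$. Rescaling, and setting $\xi=\omega a$, $\eta=b$, we arrive at the following problem.

Fix $\varphi\in[\pi/5,\pi/4)$, and let $\mathcal H_\infty$ be the space of functions with $\nabla p,\ \rho p\in L^2(Q)$ and $p(0,\cdot)=0$. Given $\hat c\ne0$ and $f\in C_0^\infty(0,\infty)$, find $p\in\mathcal H_\infty$ such that
\begin{equation}\label{lim}
\int_Q\mathfrak a_1(p,q)+\omega\int_0^\infty\big(\hat c^2\omega^2a^2p(a,0)-f(a)\big)q(a,0)\,da=0
\end{equation}
for all $q\in C_0^\infty((0,\infty)\times[0,\infty))$. We shall show that this problem is not always solvable at certain values of $\hat c$ in the upper half-plane.

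We begin by reducing it to the Abel equation
\begin{equation}\label{abel}
F=g+E\,I(\beta F),\qquad \beta(s):=\sqrt{s(2-s)} .
\end{equation}
For entire $g$, iteration along rays shows that \eqref{abel} has a unique solution $F_g$. It is entire in $E$, holomorphic for $s\notin[2,\infty)$, and continuous up to the cut from either side. For $f\in L^2(0,\infty)$ we set
\[
\tilde f(s):=\int_0^\infty f(a)\,\omega a\,e^{-(1-s)\omega^2a^2/2}\,da .
\]
This function is holomorphic in the half-plane $\Pi:=\{\Re[(1-s)\omega^2]>0\}$, which contains $0$ and does not meet $[2,\infty)$. It is bounded where $\Re[(1-s)\omega^2]\ge1$, and it is entire if $f$ has compact support.

\begin{lemma}\label{red}
Let $p$ solve \eqref{lim}, and let $F$ be the transform of $p(\cdot,0)$. Then $F=F_g$ in $\Pi$, where
\[
E=-\frac1{\sqrt2\,\hat c^2},\qquad g(s)=F(0)+\frac1{2\hat c^2}\int_0^s\tilde f .
\]
\end{lemma}

\begin{proof}
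With $L_N^{1/2}$ the Laguerre polynomials, set
\[
H_N(\xi)=\xi L_N^{1/2}(\xi^2)e^{-\xi^2/2},\qquad D_N(b)=e^{-b^2/2}\int_0^\infty u^{2N+1}e^{-u^2-2ub}du .
\]
Then $H_N''=(\xi^2-4N-3)H_N$ and $D_N''=(b^2+4N+3)D_N$. Moreover $D_N'(0)=-2d_ND_N(0)$, where $d_N:=(N+\frac12)!/N!$. The function $q=H_N(\omega a)D_N(b)$ decays rapidly and vanishes at $a=0$, so it may be used in \eqref{lim}. Integration by parts gives
\begin{equation}\label{mom}
\int_0^\infty\big[(2d_N+\hat c^2\omega^2a^2)\,p(a,0)-f(a)\big]H_N(\omega a)\,da=0 .
\end{equation}
The generating function of the Laguerre polynomials gives, for small $s$,
\[
\xi e^{-(1-s)\xi^2/2}=2^{3/2}\sum_{N\ge0}(-1)^NH_N(\xi)\,e_N(s),\qquad e_N(s):=s^N(2-s)^{-N-3/2}.
\]
Thus \eqref{mom} says that $2\mathcal DF+2\hat c^2F'=\tilde f$ near $0$, where $\mathcal D$ multiplies the coefficient of $e_N$ by $d_N$. Euler's Beta integral gives $Ie_N=\beta e_N/(\sqrt2\,d_N)$, whence $I\mathcal DF=\beta F/\sqrt2$. Applying $I^2$, we obtain \eqref{abel} near $0$. The lemma follows by analytic continuation.
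\end{proof}

Solutions of \eqref{abel} in general grow rapidly along a certain curve. We next compute the condition under which they remain bounded there.

Let $\Sigma(\zeta)$ be the root of $\Sigma^2+\Sigma^3/3=\zeta^2$ with $\Sigma\sim\zeta$ at $0$. It is holomorphic off $(-\infty,-2/\sqrt3]$, positive for $\zeta>0$, and asymptotic to $3^{1/3}\zeta^{2/3}$ at infinity. Its imaginary part has the sign of $\Im\zeta$. Hence, on closed subsectors of $|\arg\zeta|<\pi$, $|\arg\Sigma|$ stays away from $\pi$ and
\begin{equation}\label{sig}
|\Sigma|\asymp|\zeta|(1+|\zeta|)^{-1/3},\qquad|\Sigma'|\asymp(1+|\zeta|)^{-1/3}.
\end{equation}
For $E$ in the sector $\mathfrak S:=\{|E|>1,\ -\pi/3<\arg E<4\pi/3\}$ we define the simple arc
\[
s(t):=2+\Sigma(\zeta),\qquad\zeta=i\sqrt t/E,\quad t>0 .
\]
Continue $\beta$ from $(0,2)$ by passing above $s=2$. Differentiating the cubic, we find
\begin{equation}\label{eb}
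E\beta(s(t))=\dot s(t)^{-1/2}.
\end{equation}
Here and below, roots take their principal values at the beginning of the arc and are continued along it.

\begin{lemma}\label{adj}
There is a function $n(t)=n(t;E)$, holomorphic in $E\in\mathfrak S$, such that
\begin{equation}\label{n}
n(t)=\frac{\dot s(t)^{1/2}}{\sqrt\pi}\int_t^\infty\frac{n(t')\,dt'}{(s(t')-s(t))^{1/2}},\qquad|n(t)|\lesssim t^{-1/4}e^{-t/2},
\end{equation}
uniformly in $E$. It is non-zero for large $t$. As $|E|\to\infty$, it converges pointwise to a strictly positive function.
\end{lemma}

\begin{proof}
Write $n=\Sigma'(\zeta)^{1/4}t^{-1/8}e^{-t}A(t)$, which is a constant multiple of $\dot s^{1/4}e^{-t}A$. The equation becomes
\begin{gather*}
A(t)=\int_0^\infty\frac{e^{-v}}{\sqrt{\pi v}}\,\kappa(t,t+v)A(t+v)\,dv,\\
\kappa(t,t'):=\big(\dot s(t)\dot s(t')\big)^{1/4}\Big(\frac{t'-t}{s(t')-s(t)}\Big)^{1/2}.
\end{gather*}
By \eqref{sig} and the mean value inequality for the cubic, $|s(t')-s(t)|\gtrsim(t'-t)|\dot s(t')|$ for $t'>t$. Therefore
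\begin{equation}\label{kap}
|\kappa(t,t')|\lesssim(t'/t)^{1/8}\big((1+t')/(1+t)\big)^{1/24}.
\end{equation}
Further, $\kappa$ is symmetric and equals $1$ on the diagonal. Cauchy's estimates for small $v/t$, and \eqref{kap} otherwise, then give $|\kappa(t,t+v)-1|\lesssim v^2/t^2$.

The equation thus has the form $A=\mathcal MA+\mathcal RA$, where $\mathcal M$ corresponds to $\kappa=1$ and $|\mathcal RA(t)|\lesssim t^{-2}\sup_{t'\ge t}|A(t')|$. We have $\mathcal M1=1$, and $\mathcal M^2$ has kernel $e^{-v}$, so that $(1-\mathcal M^2)(g+\int_t^\infty g)=g$. It therefore suffices to solve
\[
A=1+(1+\mathcal M)\Big(\mathcal RA+\int_t^\infty\mathcal RA\Big).
\]
This is a contraction in $L^\infty(t_0,\infty)$ for a large $t_0$ independent of $E$, and $|A-1|\le1/2$ there. On $(0,t_0)$, by \eqref{kap}, the function $t^{1/8}A$ obeys a Volterra equation with bounded data and kernel $O((t'-t)^{-1/2})$. Hence it is bounded.

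Both Neumann series converge uniformly in $E$. As $|E|\to\infty$, $\kappa$ tends to the positive kernel that corresponds to $\Sigma(\zeta)=\zeta$, and $A$ converges by dominated convergence. The limit is real, hence positive on $[t_0,\infty)$, hence positive on $(0,t_0)$.
\end{proof}

For entire $g$ we now define
\[
u_g(s):=g(s)+\frac E{\sqrt\pi}\int_0^2\frac{\beta(s')F_g(s')}{(s-s')^{1/2}}\,ds',\qquad \ell_E(g):=\int_0^\infty n(t)\,u_g(s(t))\,dt ,
\]
and we set $J(E):=\ell_E(1)$. The function $J$ is holomorphic in $\mathfrak S$.

\begin{lemma}\label{zeros}
$J$ is not identically zero, and for every $\delta>0$ it has a zero with $|\arg E-\pi/4|<\delta$.
\end{lemma}

\begin{proof}
Write $F=F_1$, $u=u_1$, $j=-E\beta F$, $\psi=\arg E$ and $\tau=2-s'$. Note that $|s(t)-s'|\asymp\tau+|\Sigma|$.

\emph{Upper bounds.} Since $\beta\le1$ on $[0,2]$, iteration gives $|F|\le2e^{2|E|^2}$ there. Hence
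\begin{equation}\label{J1}
|J(E)|\lesssim|E|\,e^{2|E|^2}.
\end{equation}
Next, multiplying \eqref{abel} by $\bar j$ we get
\[
-E^{-1}\int_0^2|j|^2/\beta+\int_0^2(Ij)\,\bar j=\int_0^2\bar j .
\]
By Plancherel's theorem, the second term has argument in $[-\pi/4,\pi/4]$. If $|\psi|>\pi/4$, the first has argument in $(-3\pi/4,3\pi/4)$, so the two cannot cancel. It follows that $\|j/\sqrt\beta\|_2\le C(\psi)|E|$. Since $\beta/\tau$ is integrable, the Schwarz inequality yields
\begin{equation}\label{J2}
|J(E)|\le C(\psi)|E|\qquad\text{for }|\psi|>\pi/4,
\end{equation}
with $C(\psi)$ locally bounded.

\emph{Lower bounds.} Let $E$ be real and large, and set $M:=u(2+1/|E|)$.

If $E>0$, then $F>0$. Comparison with a constant coefficient on $[\frac12,\frac32]$ gives $F(s)\ge\exp(\frac34E^2(s-\frac12))$ there. Hence $M\ge e^{E^2/4}$.

If $E<0$, we again have $F>0$ on $[0,2)$. Indeed, inversion of $I$ gives
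\[
\frac{F(s)-1}{\sqrt s}+\frac12\int_0^s\frac{F(s)-F(s')}{(s-s')^{3/2}}\,ds'=\sqrt\pi\,E\beta(s)F(s),
\]
which is impossible at a first zero of $F$. So $j\ge0$. Furthermore,
\begin{gather*}
u(2+\Sigma)=F(2)+\frac1{\sqrt\pi}\int_0^2j\,\big[\tau^{-1/2}-(\tau+\Sigma)^{-1/2}\big]ds',\\
F(2)+\frac1{\sqrt\pi}\int_0^2j\,\tau^{-1/2}ds'=1 .
\end{gather*}
The bracket has modulus $\asymp\tau^{-1/2}\min(1,|\Sigma|/\tau)$. Hence $M\gtrsim1/|E|$.

In both cases $u(2+\Sigma)$ is a combination, with non-negative coefficients, of $1$ and of a family of kernels: $(\tau+\Sigma)^{-1/2}$ if $E>0$, and the brackets if $E<0$. Comparing the moduli of these kernels with their values at $\Sigma=1/|E|$, we find
\[
|u(s(t))|\lesssim M(t^{-1/4}+t^{1/2}).
\]
For fixed $t$ we have $|E|\Sigma\to\pm i\sqrt t$ as $E\to\pm\infty$. The kernels then have arguments within $o(1)$ of $[-\pi/2,0]$, and moduli comparable to their values at $\Sigma=1/|E|$. Therefore $\liminf\Re[e^{i\pi/4}u(s(t))]/M>0$ for every $t$. Lemma \ref{adj} and Fatou's lemma give $|J|\gtrsim M$, that is,
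\begin{equation}\label{J3}
|J(E)|\gtrsim e^{E^2/4}\quad(E\to+\infty),\qquad|J(E)|\gtrsim|E|^{-1}\quad(E\to-\infty).
\end{equation}

\emph{Conclusion.} Consider the subharmonic functions $\lambda^{-2}\log|J(\lambda E)|$ as $\lambda\to\infty$. They are locally bounded above by \eqref{J1}, and do not tend to $-\infty$ by \eqref{J3}. So a subsequence converges in $L^1_{loc}$ to a subharmonic function $\mathfrak h$ which dominates their pointwise upper limit \cite[Theorem 4.1.9]{Hor}. By \eqref{J1}--\eqref{J3},
\[
\mathfrak h\le2|E|^2,\qquad\mathfrak h\le0\ \text{ for }|\psi|>\pi/4,\qquad\mathfrak h(-1)\ge0,\qquad\mathfrak h(1)>0 .
\]
The maximum principle gives $\mathfrak h=0$ for $\psi>\pi/4$.

Suppose that $J$ has no zeros in $|\psi-\pi/4|<\delta$, with $\delta$ small. Then $\mathfrak h$ is harmonic there, and so $\mathfrak h=0$ for $\psi>\pi/4-\delta$. Thus $\mathfrak h\le0$ on both sides of the sector $-\pi/4-\delta/4<\psi<\pi/4-\delta/2$, whose opening is less than $\pi/2$. The Phragm\'en--Lindel\"of theorem gives $\mathfrak h(1)\le0$, a contradiction.
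\end{proof}

We can now prove the main result of this section.

\begin{proposition}\label{res}
There are numbers $\hat c_0\ne0$, with $\arg\hat c_0$ arbitrarily close to $3\pi/8$, such that:
\begin{itemize}
\item[\rm(i)] for $\hat c=\hat c_0$ and some $f\in C_0^\infty(0,\infty)$, problem \eqref{lim} has no solution;
\item[\rm(ii)] for $\hat c\neq\hat c_0$ near $\hat c_0$ and $f=0$, it has only the zero solution.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\arg E$ be close to $\pi/4$, which corresponds to $\arg\hat c$ close to $3\pi/8$. The arc $s(t)$ lies in the upper half-plane and has asymptotic direction close to $\pi/6$. Since $\varphi\ge\pi/5$, we have $\Re[(1-s(t))\omega^2]\to\infty$. So, if $p$ solves \eqref{lim}, the function $F_g$ of Lemma \ref{red} is bounded on the arc.

Deform the path of integration in \eqref{abel} into $[0,2]$ followed by the arc. By \eqref{eb},
\[
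F_g(s(t'))=u_g(s(t'))+\frac1{\sqrt\pi}\int_0^{t'}\frac{\dot s(t)^{1/2}F_g(s(t))}{(s(t')-s(t))^{1/2}}\,dt .
\]
We multiply by $n(t')$, integrate, and use \eqref{n}. This gives $\ell_E(g)=0$, namely,
\begin{equation}\label{comp}
F(0)\,J(E)+\frac1{2\hat c^2}\,\ell_E\Big(\int_0^s\tilde f\Big)=0 .
\end{equation}

Let $\hat c_0$ correspond to a zero $E_0$ given by Lemma \ref{zeros}. For nearby $E\ne E_0$ and $f=0$, \eqref{comp} gives $F(0)=0$. Then $F\equiv0$, so $p(\cdot,0)=0$, and $p=0$ by \eqref{bulk}. This proves (ii).

Suppose that (i) fails. Letting $f$ tend to a point mass in \eqref{comp}, and using $\ell_{E_0}(1)=0$, we get $\ell_{E_0}(e^{ys})=0$ for all $y$ on a ray. Since $|s(t)|\lesssim1+t^{1/3}$, this expression is entire in $y$, and so vanishes identically. Now $\ell_{E_0}$ is a finite measure, equal to $n\,dt$ on the arc plus a measure on $[0,2]$. Its support lies in $\Im s\ge0$, and
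\[
(s-s_0)^{-1}=-i\int_0^\infty e^{iy(s-s_0)}dy\qquad\text{for }\Im s_0<0 .
\]
So its Cauchy transform vanishes in the lower half-plane, and hence on the connected complement of $[0,2]$ and the arc. These have zero area, so the measure is zero. This contradicts $n\not\equiv0$.
\end{proof}

\section{Instability of the Oseen Wake}

In this section we show that \eqref{ray} has a non-trivial solution with $\Im c>0$, and that the instability survives when viscosity and cross-flow are restored.

We look for $p$ odd in $x_2$. The parabolic coordinates map $Q$ conformally onto $\{x_2>0\}$, with $|dx|^2=(\xi^2+\eta^2)(d\xi^2+d\eta^2)$. Substituting $\xi=\omega a$, $\eta=b$ turns $W$ into
\[
W_\varphi:=e^{-b^2}\Lambda(\omega^2a^2+b^2),\qquad\Lambda(\zeta):=\frac1{\sqrt\pi}\int_0^\infty\frac{e^{-t}\,dt}{\sqrt{t(t+\zeta)}} .
\]
We have $\Lambda(\zeta)\sim\zeta^{-1/2}$ at infinity and $\Lambda(\zeta)\sim\pi^{-1/2}\log(1/\zeta)$ at zero. For $0\le\varphi\le\pi/4$ the integral shows that $-\varphi\le\arg W_\varphi\le0$ and $|W_\varphi|\asymp W_0$.

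Throughout, $|\arg c-3\pi/8|<1/100$, and
\[
U:=W_\varphi/c,\qquad S:=(1-U)^{-2},\qquad\mathfrak B_\varphi(p,q):=\int_QS\,\mathfrak a_k(p,q).
\]
Then $|S|\asymp(1+|U|)^{-2}$. Let $\mathcal H$ be the completion of $C_0^\infty(Q)$ in the norm given by
\[
\|p\|^2:=\int_Q\mathfrak e,\qquad\mathfrak e:=|S|\big(|\nabla p|^2+k^2\rho^2|p|^2\big).
\]
Different values of $k,c,\varphi$ give equivalent norms. We regard $\mathfrak B_\varphi$ as an operator from $\mathcal H$ to its dual. The kernel of $\mathfrak B_0$ consists of solutions of \eqref{ray}.

\begin{lemma}\label{rot}
For $0\le\varphi<\pi/4$, $\mathfrak B_\varphi$ is Fredholm of index $0$. If $\mathfrak B_0$ is invertible, so is $\mathfrak B_\varphi$.
\end{lemma}

\begin{proof}
The family $\mathfrak B_\varphi$ is holomorphic for complex $\varphi$ in a strip $-\delta<\Re\varphi<\pi/4$. The argument of $S$ is continuous and has limits at $\rho=0$ and $\rho=\infty$. Choose a smooth unimodular function $M$, constant near $0$ and near $\infty$, with $\arg(MS)$ uniformly close to $-\Re\varphi$. As in \eqref{bulk}, $\Re\mathfrak B_\varphi(p,M\bar p)$ controls $\|p\|^2$ up to the $L^2$-norm of $p$ on an annulus. This gives the Fredholm property.

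If $\mathfrak B_0$ is invertible, the set of $\varphi$ at which invertibility fails is discrete, by the analytic Fredholm theorem. This set is also invariant under imaginary translations of $\varphi$, because these amount to real dilations of $a$. Hence it is empty.
\end{proof}

We shall take $\varphi$ close to $\pi/4$. The reason is the next lemma, which says that the rotated wake carries no short waves.

\begin{lemma}\label{ode}
Let $\alpha\neq0$, $\arg\alpha=-\pi/4$. The equation $(Sp')'=\alpha^2Sp$, with $S=(1-U(b))^{-2}$, has no non-trivial solution with $\int|S||p|^2db<\infty$ in either of the following cases:
\begin{itemize}
\item[\rm(i)] $b>0$, $p(0)=0$, and $U=Ze^{-b^2}$ with $\arg Z=-5\pi/8$;
\item[\rm(ii)] $b\in\R$, and $U=Ze^{-2b}$ with $Z\notin[0,\infty)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $p$ be the decaying solution. Then $y:=-\alpha p/p'\to1$ as $b\to\infty$. With a dot denoting $-d/db$,
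\[
\dot y=\alpha(1-y^2)-4bwy,\qquad w:=U/(U-1).
\]
Put $\delta:=2\arg(1-U)\in(0,3\pi/4)$. Then $\arg w=3\pi/8-\delta/2$ and $\dot\delta=4b\Im w$. Write $y=\varrho e^{-i\vartheta}$. We claim that, as $b$ decreases and as long as $y\ne0$,
\begin{equation}\label{reg}
-\pi/4\le\vartheta\le\pi/4+\delta,\qquad\varrho\le\sqrt{12}\,\cos^2(\vartheta/2).
\end{equation}
This holds for large $b$. By Nagumo's invariance criterion, it suffices to check that the field does not point outward on the boundary of this region. We have
\[
\dot\vartheta=\dot\delta-|\alpha|\big[\varrho^{-1}\sin(\vartheta-\pi/4)+\varrho\sin(\vartheta+\pi/4)\big].
\]
This is positive at $\vartheta=-\pi/4$. At $\vartheta=\pi/4+\delta$ the bracket equals $\varrho^{-1}\sin\delta+\varrho\cos\delta$, which is positive if $\delta\le\pi/2$. It is also positive if $\delta>\pi/2$, because then $\varrho\le\sqrt{12}\cos^2(3\pi/8)<1$ and $\sin\delta>|\cos\delta|$.

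The last inequality in \eqref{reg} reads $\Re v\ge v_0:=12^{-1/4}$, where $v:=y^{-1/2}$ satisfies
\[
\dot v=\tfrac12\alpha(v^{-1}-v^3)+2bwv .
\]
Here $\arg(wv)\in[-\pi/8,\pi/2]$, so $\Re(wv)\ge0$. On the boundary we have $v=v_0(1+it)$ with $t>-1$, and
\[
\Re\big[\alpha(v^{-1}-v^3)\big]=\frac{|\alpha|v_0^3}{\sqrt2}\,\frac{1-t}{1+t^2}\,\big[12-(1+t^2)(1+4t+t^2)\big]\ge0,
\]
since the last bracket has the sign of $1-t$. This proves \eqref{reg}.

In particular, $y$ stays bounded. It could reach $0$ only from the direction $-\alpha$, that is, with $\vartheta\to5\pi/4$ modulo $2\pi$. This is excluded by \eqref{reg}. Hence $p(0)\ne0$.

(ii) In the variable $U$ the equation is Fuchsian, with singular points $0,1,\infty$. The integrability condition selects the Frobenius solutions that behave like $U^{\alpha/2}$ at $0$ and like $U^{1-\sqrt{1+\alpha^2/4}}$ at $\infty$. Both properties persist under analytic continuation in $\C\setminus[0,\infty)$. We may therefore assume $Z<0$. Then $S>0$ and $\int S(|p'|^2+\alpha^2|p|^2)\,db=0$. Since $\alpha^2$ is imaginary, $p=0$.
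\end{proof}

We now let $h:=|c|$ be small. Fix $N_0$ so that $|\arg W_\varphi+\varphi|\le1/100$ whenever $a\ge N_0(1+b)$. Define the following subsets of $Q$:
\begin{gather*}
\mathcal L:=\{|U|\ge1/100\},\qquad\mathcal L':=\mathcal L\cap\{a\le N_0(1+b)\},\\
\mathcal W:=\{a<h^{-21/20},\ b<h^{-1/20}\}.
\end{gather*}
On $\mathcal L$ we have $a\lesssim1/h$ and $b^2\lesssim\log(1/h)$, so $\mathcal W$ contains a large neighborhood of $\mathcal L$ in $Q$. The part of the energy which may enter $\mathfrak B_\varphi$ with an unfavorable phase is
\[
\mathfrak n:=|S|\big(1_{\mathcal L}|p_a|^2+1_{\mathcal L'}|p_b|^2\big).
\]
For solutions, this part is negligible.

\begin{lemma}\label{layer}
For every $\delta>0$ there is $\delta'>0$ with the following property. Let
\[
h<\delta',\qquad0<\pi/4-\varphi<\delta',\qquad|\arg c-3\pi/8|<\delta',\qquad k\le h^{5/4}.
\]
If $p\in\mathcal H$ and $\mathfrak B_\varphi(p,q)=0$ for all $q\in C_0^\infty(\mathcal W)$, then $\int_Q\mathfrak n\le\delta\int_{\mathcal W}\mathfrak e$.
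\end{lemma}

\begin{proof}
Consider a sequence of solutions with $h\to0$, $\varphi\to\pi/4$ and $\arg c\to3\pi/8$. We must show that $\int\mathfrak n=o(\int_{\mathcal W}\mathfrak e)$.

Divide each strip $j\le b\le j+1$ into squares of side $1/(j+1)$. In each square $T$ that meets $\mathcal L$, choose a point $P=(a_0,b_0)\in\mathcal L$, and set
\[
\lambda=1+b_0,\qquad w_T^1=(1+\lambda|(a,b)-P|)^{-4},\qquad w_T^2=(1+\lambda|a-a_0|)^{-2}.
\]
We claim that, along any subsequence and for any choice of squares,
\begin{equation}\label{cell}
\int_T\mathfrak n=o\Big(\int_{\mathcal W}w\,\mathfrak e\Big),\qquad
w=\begin{cases}w_T^1&\text{if }|P|\to\infty\text{ and }|U(P)|\to\infty,\\ w_T^2&\text{if }U(P)\text{ is bounded},\\ 1&\text{if }P\text{ is bounded}.\end{cases}
\end{equation}

\emph{The claim implies the lemma.} We have $\sum_Tw_T^1\lesssim1$. By \eqref{cell} and a diagonal argument, the squares with $|P|\ge N$ and $|U(P)|\ge N$ contribute in the limit an arbitrarily small fraction of $\int_{\mathcal W}\mathfrak e$, if $N$ is large. Fix such an $N$. The points with $|U(P)|\le N$ satisfy $b_0^2+\log|P|=\log(1/h)+O_N(1)$. Over each unit interval of $a$ they therefore occupy $O_N(1)$ adjacent rows of squares, so that $\sum w_T^2\le C(N)$ for these squares. Their contribution is $o(\int_{\mathcal W}\mathfrak e)$. So is that of the finitely many squares with $|P|\le N$.

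\emph{The first two cases of \eqref{cell}.} Here $|P|\to\infty$. If $b_0$ is bounded, use the coordinates $(X,Y)=(a-a_0,b)$. If $b_0\to\infty$, extend $p$ as an odd function of $a$ and use $(X,Y)=\lambda((a,b)-P)$. Divide $S$ by $|S(P)|$ and normalize $p$ by $\int_{\mathcal W}w\,\mathfrak e=1$.

Since $k\rho\to0$ uniformly in $\mathcal W$, the zeroth-order term of the equation tends to zero in $L^2_{loc}$. By local elliptic estimates, a subsequence of the gradients converges strongly in $L^2_{loc}$. The limit solves
\[
(Sp_Y)_Y-iSp_{XX}=0,\qquad\int w|S||\nabla p|^2<\infty .
\]
If $b_0$ is bounded, the domain is $Y>0$ and $p(X,0)=0$. Otherwise it is the whole plane. Up to a constant factor, $S$ is given by
\[
\begin{array}{l|cc}
&b_0\text{ bounded}&b_0\to\infty\\ \hline
|U(P)|\to\infty&e^{2Y^2}&e^{4Y}\\
U(P)\text{ bounded}&(1-Ze^{-Y^2})^{-2}&(1-Ze^{-2Y})^{-2}
\end{array}
\]
with $Z$ as in Lemma \ref{ode}. The function $g:=S^{1/2}p_X$ satisfies
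\[
-g_{YY}+Vg+ig_{XX}=0,\qquad V:=(S^{1/2})''/S^{1/2}.
\]

In the first row of the table, $V=4Y^2+2$ or $V=4$. The equation is coercive after multiplication by $e^{i\pi/4}$, and $g$ grows at most polynomially. Testing with $\bar g$ times a slowly decaying exponential gives $g=0$.

In the second row, $g$ is a tempered distribution in $X$ with values in $L^2(dY)$. The potential $V$ is bounded and tends to $0$ or $4$ at infinity. So, for real $l\ne0$, the operator $-\partial_Y^2+V-il^2$ is Fredholm of index $0$, and it is invertible by Lemma \ref{ode}. The Fourier transform of $g$ in $X$ is therefore supported at $l=0$, that is, $g$ is a polynomial in $X$. Its leading coefficient is an $L^2$ solution of $g''=Vg$. Non-zero solutions of this equation are asymptotic to non-zero affine functions as $Y\to+\infty$. Hence again $g=0$.

Thus $p_X=0$ in all four cases. If $T$ meets $\mathcal L'$, then $b_0\to\infty$, and we also need $p_Y=0$. This holds because $Sp_Y$ is constant, $1/|S|$ grows exponentially as $Y\to-\infty$, and the weighted energy is finite.

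\emph{The third case.} On bounded sets, $S/c^2=W_{\pi/4}^{-2}(1+o(1))$ uniformly. Normalize by $\int_{\mathcal W}\mathfrak e=h^2$. A weak limit $p$ vanishes on $\partial Q$, satisfies $\int_Q|W_{\pi/4}|^{-2}|\nabla p|^2<\infty$, and solves the equation with coefficient $W_{\pi/4}^{-2}$ and $k=0$.

For $\rho\ge1$ the weight is $\asymp\rho^2e^{2b^2}$. So $p(a,b)$ has a limit as $b\to\infty$, and this limit is zero by the bound on $p_a$ and the condition $p(0,b)=0$. Hardy's inequality in $b$ then gives $\int_Q|W_{\pi/4}|^{-2}|p|^2<\infty$. We may thus test with $\bar p$, and obtain
\[
\int_QW_{\pi/4}^{-2}\big(-i|p_a|^2+|p_b|^2\big)=0 .
\]
Since $0<\arg W_{\pi/4}^{-2}<\pi/2$ in $Q$, taking real parts gives $p=0$. Caccioppoli's inequality shows that the energy on $T$ tends to zero. This inequality also applies at the origin, where $\arg W_\varphi\to0$, with a cut-off that is constant near that point.
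\end{proof}

\begin{proposition}\label{inv}
There are $k>0$, $c$ with $\Im c>0$, and a non-zero $p\in H^1(\R^2)$, odd in $x_2$, which solves \eqref{ray} for $x_2\neq0$.
\end{proposition}

\begin{proof}
Take $\delta'<1/100$ from Lemma \ref{layer} with $\delta=1/16$, and fix $\varphi\in(\pi/4-\delta',\pi/4)$. Take $\hat c_0$ and $f$ from Proposition \ref{res}, together with a closed disc $D$ centered at $\hat c_0$ on which (ii) holds and $|\arg\hat c-3\pi/8|<\delta'$. For large $L$ and $\hat c\in D$, set
\[
k=L^{-2},\qquad c=(\pi/8)^{1/4}L^{-3/2}\hat c,\qquad b_*=L^{1/10}.
\]
Then $k\le h^{5/4}$, the set $\mathcal W$ lies below $b=b_*$, and $S\to1$ uniformly outside $\mathcal W$ as $L\to\infty$. Consider the problem
\begin{equation}\label{forced}
\mathfrak B_\varphi(p,q)=\frac\omega L\int_0^\infty f(a/L)\,q(a,b_*)\,da\qquad\text{for all }q\in\mathcal H .
\end{equation}
Since $|W_\varphi|\lesssim e^{-b^2}/a$, we have
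\begin{equation}\label{resist}
\int_0^b|S(a,b')|^{-1}db'\lesssim b+L^3a^{-2}.
\end{equation}
So the right-hand side of \eqref{forced} is $O(\|q\|)$, uniformly in $L$, even with absolute values under the integral.

\emph{Step 1: an a priori estimate.} We show that solutions of \eqref{forced} satisfy, for a fixed $A$ and all large $L$,
\begin{equation}\label{gard}
\|p\|^2\lesssim\|p\|+L^{-2}\int_{(0,AL)^2}|S||p|^2 .
\end{equation}
Outside $\mathcal L$ we have $|\arg S|<0.03$. On $\mathcal L\setminus\mathcal L'$ we have $-3\pi/4-0.06\le\arg S\le0$. Therefore
\begin{equation}\label{wall}
\Re\big[e^{i\pi/8}S(\omega^{-1}|p_a|^2+\omega|p_b|^2)\big]\ge\tfrac14|S||\nabla p|^2-2\mathfrak n .
\end{equation}
We shall use this phase near the wake, and the phase of \eqref{bulk} away from it.

Let $\delta_1$ be small. Choose a cut-off $\chi(t)\in[0,1]$ with $|t\chi'|\le\delta_1$, equal to $0$ for $t\ge\delta_1$ and to $1$ for $t\le t_1$, where $t_1>0$. Fix $A>2/t_1$, and evaluate $\chi$ at
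\[
t=k(a+AL)\,d,\qquad d:=b+1+L^3(a+AL)^{-2}.
\]
On $\mathcal W$ we have $t\le1/A+o(1)$, so $\chi=1$ there. On the support of $\chi$ we have $d\le L$ and $k\rho+|\nabla\chi|\lesssim\delta_1/d$. Set $M=\chi e^{i\pi/8}+(1-\chi)e^{-i\varphi}$. From \eqref{bulk}, \eqref{wall} and Lemma \ref{layer} we get
\[
\Re\mathfrak B_\varphi(p,M\bar p)\ge C^{-1}\|p\|^2-C\delta_1^2\int_{\operatorname{supp}\chi}|S||p|^2d^{-2},
\]
with $C$ independent of $\delta_1$, $A$ and $L$.

For $a\ge AL$, \eqref{resist} shows that $(\int_b^\infty d^{-2})(\int_0^b|S|^{-1})\lesssim1$. This is Muckenhoupt's condition for the Hardy inequality $\int_0^\infty|p|^2d^{-2}db\lesssim\int_0^\infty|S||p_b|^2db$. So this part of the last integral is absorbed if $\delta_1$ is small. For $a\le AL$ we have $d\ge L/(4A^2)$. This proves \eqref{gard}.

\emph{Step 2: the limit $L\to\infty$.} Let $p_L$ be solutions of \eqref{forced} with $\|p_L\|$ bounded and $\hat c_L\to\hat c$. The functions $p_L(La,Lb+b_*)$ are bounded in $\mathcal H_\infty$. A subsequence converges weakly to some $p$. The functions and their traces also converge strongly in $L^2$ on bounded sets.

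We claim that $p$ solves \eqref{lim}. Given a test function $q$ for that problem, put $G(a,b):=\int_0^bS^{-1}db'$ and use in \eqref{forced}
\[
q_L=\begin{cases}q\big(a/L,(b-b_*)/L\big)&\text{for }b\ge b_*,\\ q(a/L,0)\,G(a,b)/G(a,b_*)&\text{for }b\le b_*.\end{cases}
\]
Let $a\asymp L$ and $b\le b_*$. Then $G=O(L)$ and $G_a=O(1)$. Since $\int_0^\infty e^{-2b^2}db=(\pi/8)^{1/2}$,
\[
G(a,b_*)=\frac{L^3}{\hat c^2\omega^2a^2}\,(1+o(1)).
\]
In the strip $b<b_*$, the terms containing $\partial_aq_L$ or $k^2$ are therefore $O((b_*/L)^{1/2})$. The remaining term equals
\[
\omega\int_0^\infty\frac{p_L(a,b_*)\,q(a/L,0)}{G(a,b_*)}\,da ,
\]
which tends to $\hat c^2\omega^3\int_0^\infty a^2p(a,0)q(a,0)\,da$. This proves the claim.

Moreover, if $p=0$, the last term in \eqref{gard} tends to zero. Only the strip needs attention. There $|S(a,b)|\lesssim|S(a,b')|$ for $b\le b'$, so that
\[
\int_0^{b_*}|S||p_L|^2db\lesssim b_*|p_L(a,b_*)|^2+b_*^2\int_0^{b_*}|S||\partial_bp_L|^2db ,
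\]
and the strip contributes $O(b_*/L)$.

\emph{Step 3: existence of an eigenvalue.} Suppose that $\mathfrak B_\varphi$ is invertible for all $\hat c\in D$ and all large $L$. Then \eqref{forced} has a solution $p_L(\hat c)$, holomorphic in $\hat c$. These solutions are bounded on $\partial D$ uniformly in $L$. Otherwise we divide by their norms and apply Step 2. The limit solves \eqref{lim} with $f=0$, so it vanishes by Proposition \ref{res}(ii), and this contradicts \eqref{gard}.

The norms belonging to different $\hat c\in D$ are equivalent uniformly in $L$. So $\|p_L(\hat c_0)\|$ is bounded, by the maximum principle. Step 2 then yields a solution of \eqref{lim} at $\hat c_0$, against Proposition \ref{res}(i). Hence $\mathfrak B_\varphi$ fails to be invertible for some $k$ and $c$. By Lemma \ref{rot}, the kernel of $\mathfrak B_0$ contains some $p\ne0$.

\emph{Step 4: regularity at the origin.} Return to the variables $x$. It remains to show that $\nabla p\in L^2$ near $x=0$, where $S\sim\pi c^2/\log^2r$. Test the equation with $\chi^2m_N^2\bar p$, where $m_N=\min(N,\log(1/r))$ and $\chi$ is now a radial cut-off with small support. We have $|\nabla m_N|\le m_N/(r|\log r|)$. So the term containing $\nabla m_N$ is absorbed by means of the Poincar\'e inequality on half-circles. Letting $N\to\infty$ completes the proof.
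\end{proof}

We now restore viscosity. Given a field $\mathbf U(x)$, the Navier--Stokes equations linearized about $2e_1+\mathbf U$ lead to the eigenvalue problem
\begin{equation}\label{eig}
\sigma\mathbf v+2\partial_1\mathbf v-\Delta\mathbf v+\Div(\mathbf U\otimes\mathbf v+\mathbf v\otimes\mathbf U)+\nabla\mathsf p=0,\qquad\Div\mathbf v=0 .
\end{equation}

\begin{theorem}\label{wake}
There are $k,R_*>0$ such that, for every $R\ge R_*$, problem \eqref{eig} in $\R^3$ with $\mathbf U=-RWe_3$ has a solution $\mathbf v=v(x)e^{-ikz}$ with $\Re\sigma>0$ and $0\ne v\in H^1(\R^2)$.
\end{theorem}

\begin{proof}
Take $k$ from Proposition \ref{inv}. Put $\sigma=-ikRc$, $\mathsf p=-ikR\,p(x)e^{-ikz}$, $\nu=1/(kR)$, and
\[
A_\nu:=W-c-i\nu(2\partial_1-\Delta+k^2).
\]
With $v_3=\Div v_h/(ik)$, problem \eqref{eig} is equivalent to
\[
A_\nu v_h=\nabla p,\qquad(\Delta-k^2)p=2\nabla W\cdot v_h .
\]
Let $c$ range in a compact subset of $\Im c>0$, and let $0\le\nu\le1$. The imaginary and real parts of $\int(A_\nu v)\bar v$ show that $A_\nu$ is invertible in $L^2$, that $\|A_\nu^{-1}\|\le1/\Im c$, and that $W^{1/2}A_\nu^{-1}$ is uniformly bounded. Consider
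\[
\mathcal K_\nu(c)\,p:=2(k^2-\Delta)^{-1}\big(\nabla W\cdot A_\nu^{-1}\nabla p\big)
\]
on the functions in $H^1(\R^2)$ that are odd in $x_2$. This operator is bounded, because $|\nabla W|\lesssim1/r$ and odd functions satisfy $\|q/r\|_2\lesssim\|\nabla q\|_2$.

Split $\nabla W$ into its parts in $r<\delta$ and $r>\delta$. The first contributes $O(|\log\delta|^{-1/2})$ to the norm of $\mathcal K_\nu$, uniformly in $\nu$. Multiplication by the second is compact from $L^2$ to $H^{-1}$. Also, the adjoint of $A_\nu^{-1}$ converges strongly to that of $A_0^{-1}$, as one checks on $C_0^\infty(\R^2\setminus\{0\})$. Hence $\mathcal K_\nu$ is compact, and $\mathcal K_\nu\to\mathcal K_0$ in norm, locally uniformly in $c$.

By Proposition \ref{inv}, $1+\mathcal K_0(c)$ is singular at some $c$ with $\Im c>0$. This point is isolated, since $\mathcal K_0\to0$ as $\Im c\to\infty$. By Rouch\'e's theorem for operator functions, $1+\mathcal K_\nu$ has a null vector $p\neq0$ at a nearby $c$, for all small $\nu>0$. Then $v_h=A_\nu^{-1}\nabla p\in H^2$, and $\Re\sigma=kR\Im c>0$.
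\end{proof}

\section{Time-Periodic Bifurcation of the Flow Past a Yawed Cylinder}

Let $\mathcal C\subset B_1$ be the closure of a smooth plane domain which contains the origin and has connected exterior. Consider a cylinder of cross-section $d\,\mathcal C$ in a liquid of kinematic viscosity $\bar\nu$, and let $V_\perp>0$ be the component of the stream normal to the axis. We take $V_\perp/2$ and $2\bar\nu/V_\perp$ as units of velocity and length, and set
\[
\ep:=V_\perp d/(2\bar\nu),\qquad\Omega:=\R^2\setminus\ep\mathcal C .
\]
The flow is then governed by
\begin{equation}\label{NS}
\begin{gathered}
\mathbf V_t+\mathbf V\cdot\nabla\mathbf V=\Delta\mathbf V-\nabla P,\qquad\Div\mathbf V=0\qquad\text{in }\Omega\times\R,\\
\mathbf V=0\ \text{ on }\partial\Omega\times\R,\qquad\mathbf V\to(2,0,\mu)\ \text{ as }|x|\to\infty .
\end{gathered}
\end{equation}
The Reynolds number based on $d$ and on the speed of the stream is $\mathsf{Re}=\ep\sqrt{4+\mu^2}$. Our bifurcation parameter is $\mu\ge0$.

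For fields independent of $z$ we use the following spaces of functions on $\R^2$:
\[
\mathcal X:=\{v\in L^{3,\infty}:\nabla v\in L^2\}\subset L^4,\qquad\mathcal Y:=L^{3/2,\infty}\cap L^2 .
\]
The product of two functions in $L^{3,\infty}\cap L^4$ lies in $\mathcal Y$, with the corresponding estimate.

\begin{lemma}\label{oseen}
Let $\ep<1/2$. There is a linear map which assigns to each tensor $F\in\mathcal Y$ and each constant vector $e$ a solenoidal field $v=\mathcal S(F,e)\in\mathcal X$, equal to $e$ on $\ep\mathcal C$, that solves $2\partial_1v-\Delta v+\nabla p=-\Div F$ weakly in $\Omega$. Uniformly in $\ep$,
\[
\|v\|_{\mathcal X}\lesssim\|F\|_{\mathcal Y}+|e|\,|\log\ep|^{-1/2}.
\]
The same holds for the scalar equation without pressure. In that case $v=\Gamma*(g-\Div F)$, with $g$ supported in $\ep\mathcal C$.
\end{lemma}

\begin{proof}
Let $v_0:=-\Gamma*{\rm P}\Div F$. Plancherel's theorem, the boundedness of the Riesz transforms, and the weak Young inequality $L^{3/2,\infty}*L^{3/2,\infty}\subset L^{3,\infty}$ give $\|v_0\|_{\mathcal X}\lesssim\|F\|_{\mathcal Y}$.

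Let $\mathcal N$ be the space of solenoidal $g\in H^{-1}(\R^2)$ which annihilate all solenoidal $H^1$ fields vanishing on $\ep\mathcal C$. Cutting off stream functions, we see that $|\langle g,v\rangle|\lesssim\|g\|_{H^{-1}}\|v\|_{H^1(B_2)}$ for solenoidal $v$. So $g={\rm P}(g_0+\Div g_1)$, with $g_0,g_1\in L^2(B_2)$ of norm $\lesssim\|g\|_{H^{-1}}$. Since $\Gamma\in L^{3,\infty}$ and its Fourier transform is locally integrable, we get $\|\Gamma*g\|_{\mathcal X}\lesssim\|g\|_{H^{-1}}$. Moreover,
\[
\langle g,\Gamma*g\rangle=\int\frac{|\xi|^2|\hat g|^2}{|\xi|^4+4\xi_1^2}\,d\xi\gtrsim\|g\|_{H^{-1}}^2 .
\]
By the Lax--Milgram theorem there is $g\in\mathcal N$ with $\langle g',\Gamma*g\rangle=\langle g',e-v_0\rangle$ for all $g'\in\mathcal N$. Then $v:=v_0+\Gamma*g$ is the required field.

In the last pairing, $e$ may be replaced by the field obtained by cutting off its linear stream function logarithmically between $r=\ep$ and $r=1$. That field has $H^1$-norm $\lesssim|e||\log\ep|^{-1/2}$, which gives the estimate. The scalar case is the same, without ${\rm P}$.
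\end{proof}

\begin{proposition}\label{steady}
For small $\ep$ and every $\mu$, problem \eqref{NS} has the steady solution
\[
\mathbf V_\mu=\big(2e_1+u,\ \mu(1-\theta)\big),
\]
where $u,\theta\in\mathcal X$ do not depend on $\mu$ and $\|u\|_{\mathcal X}\lesssim|\log\ep|^{-1/2}$. Moreover, there are numbers $q_\ep\sim\sqrt\pi/|\log\ep|$ such that $\theta/q_\ep\to W$ in $L^4(\R^2)$ as $\ep\to0$.
\end{proposition}

\begin{proof}
We solve $u=\mathcal S(u\otimes u,-2e_1)$, and then $\theta=\mathcal S(\theta u,1)$, by contraction in $\mathcal X$. By elliptic regularity, $u$ and $\theta$ are smooth in $\overline\Omega$ and tend to zero uniformly at infinity. The maximum principle gives $0\le\theta\le1$. So, in the representation
\[
\theta=\Gamma*g-\Gamma*\Div(\theta u),
\]
the distribution $g$, which is the jump of the normal derivative of $\theta$, is a positive measure on $\partial\Omega$. Denote its mass by $2\sqrt\pi\,q_\ep$.

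The first term is $O(q_\ep)$ in $L^{3,\infty}\cap L^4$, and after division by $q_\ep$ it tends to $W$ in $L^4$. By absorption, the second is $O(q_\ep|\log\ep|^{-1/2})$ in $\mathcal X$. This proves the convergence.

Finally, average the representation over $\ep\mathcal C$. The average of a function $v$ over this set is $O(|\log\ep|^{1/2}\|v\|_{\mathcal X})$. We obtain $1=q_\ep(\pi^{-1/2}|\log\ep|+O(1))$.
\end{proof}

\begin{remark}
The plane flow $2e_1+u$ is that of Finn \& Smith \cite{FS}. For small $\ep$ it is the only plane solution with finite Dirichlet integral \cite{KR}.
\end{remark}

From now on we use the parameter
\[
R:=q_\ep\,\mu .
\]
In the frame moving along the axis with speed $\mu$, the steady flow is $2e_1+\mathbf U$, where $\mathbf U=(u,-R\theta/q_\ep)$. By Proposition \ref{steady}, $\mathbf U\to-RWe_3$ in $L^4(\R^2)$ as $\ep\to0$.

Let $k$ and $R_*$ be as in Theorem \ref{wake}. For an integer $m\ge1$, let $T_m(\sigma,R)$ be the operator defined by the weak form of \eqref{eig} on the solenoidal fields $v(x)e^{-imkz}$ with $v\in H^1_0(\Omega)$. Multiplication by $\mathbf U$ is compact from $H^1$ to $L^2$. So $T_m$ is a holomorphic family of Fredholm operators of index $0$ for $\Re\sigma>-k^2$, and it is invertible for large $\Re\sigma$. We call $\sigma$ an \emph{eigenvalue} if some $T_m(\sigma,R)$ is not invertible. We call the flow \emph{unstable} if it has an eigenvalue with $\Re\sigma>0$.

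\begin{lemma}\label{spec}
There is $R_0>0$ such that, for every $R^*>R_*$ and all sufficiently small $\ep$:
\begin{itemize}
\item[\rm(i)] for $0\le R\le R_0$ there are no eigenvalues with $\Re\sigma\ge0$;
\item[\rm(ii)] for $0\le R\le R^*$, the eigenvalues with $\Re\sigma\ge0$ satisfy $|\sigma|+m\le C(R^*)$;
\item[\rm(iii)] for $R_*\le R\le R^*$ the flow is unstable.
\end{itemize}
\end{lemma}

\begin{proof}
Test \eqref{eig} with $\bar{\mathbf v}$. By Ladyzhenskaya's inequality, the term containing $\mathbf U$ is $O(\|\mathbf U\|_4\|\mathbf v\|_2^{1/2}\|\nabla\mathbf v\|_2^{3/2})$. If $\Re\sigma\ge0$, the real part gives
\[
mk\|\mathbf v\|_2\le\|\nabla\mathbf v\|_2\lesssim\|\mathbf U\|_4^2\|\mathbf v\|_2 ,
\]
and the same identity then bounds $|\sigma|$. This proves (i) and (ii).

For (iii), we first observe that the fields vanishing near $x=0$ are dense among all solenoidal fields $v(x)e^{-ikz}$ with $v\in H^1(\R^2)$. Indeed, such a field is the curl of a potential in $H^2$. We may take the potential smooth and compactly supported and, after adding a gradient, zero at $x=0$. Its logarithmic cut-offs then converge to it in $H^2$.

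Suppose that (iii) fails along $\ep_n\to0$, $R_n\to R$. Let $\sigma_0$ be the eigenvalue given by Theorem \ref{wake}. Take a closed disc about $\sigma_0$ in $\Re\sigma>0$ which contains no other eigenvalue of the whole-space problem with $m=1$. The inverses of $T_1(\sigma,R_n)$ are uniformly bounded on its boundary. Otherwise there would be unit vectors $v_n$ with $T_1(\sigma_n,R_n)v_n\to0$. By the density just proved, their weak limit solves the whole-space problem, and so is zero. The term containing $\mathbf U$ then tends to zero, and coercivity of the remaining terms gives $v_n\to0$, a contradiction.

By the maximum principle, the inverses are also bounded at $\sigma_0$. Passing to the weak limit, we find that the whole-space problem at $\sigma_0$ is solvable for every right-hand side. This contradicts the Fredholm alternative.
\end{proof}

Fix a small $\ep$, and let $R_c\in[R_0,R_*]$ be the infimum of the values $R\ge0$ for which the flow is unstable. Instability is an open condition, so the flow is not unstable for $R\le R_c$. Near any given point $(\sigma,R)$, the eigenvalues of $T_m$ are the zeros of a holomorphic determinant, obtained by Lyapunov--Schmidt reduction. Hence they form finitely many branches, given by Puiseux series in $R$.

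\begin{lemma}\label{cross}
Every branch issuing from an imaginary eigenvalue at $R_c$ has $\Re\sigma<0$ immediately to the left of $R_c$, and $\Re\sigma\ne0$ immediately to the right. At least one has $\Re\sigma>0$ on the right.
\end{lemma}

\begin{proof}
The last statement follows from the definition of $R_c$ and Lemma \ref{spec}(ii). For the others, it suffices to show that no $R_1\le R_c$ has a branch which is purely imaginary on a right neighborhood of $R_1$.

Suppose that such points exist. Their infimum, which we again call $R_1$, is at least $R_0$. It has the same property, by Lemma \ref{spec}(ii) and the finiteness of the number of branches. The corresponding series $\sum_j\sigma_j(R-R_1)^{j/l}$ has purely imaginary coefficients.

If this series contains a non-integer exponent, consider the first one, $j/l$. Continuation to $R<R_1$ multiplies that term by $e^{\pm i\pi j/l}$, while the preceding terms remain imaginary. One of the two signs yields an eigenvalue with $\Re\sigma>0$, which is impossible for $R<R_c$. So all exponents are integers. But then the branch is also imaginary to the left of $R_1$, against the definition of $R_1$.
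\end{proof}

We are now in a position to prove our main result.

\begin{theorem}\label{main}
There are absolute constants $k>0$ and $0<R_0<R_*$ such that, for every cross-section $\mathcal C$, every $R^*>R_*$ and all sufficiently small $\ep$, the following properties hold, with $R=q_\ep\mu$ and $q_\ep\sim\sqrt\pi/|\log\ep|$.

\smallskip\noindent
{\rm(a) Instability.} The steady flow $\mathbf V_\mu$ is unstable for $R_*\le R\le R^*$. The threshold $R_c=q_\ep\mu_c$ of instability to modes of axial period $2\pi/k$ lies in $[R_0,R_*]$.

\smallskip\noindent
{\rm(b) Bifurcation.} There is a real-analytic family
\[
\big(\bar{\mathbf v}(s),\mathbf w(s),\gamma(s),\mu(s)\big)\in\mathcal X\times H^1_0\big(\Omega\times(\R/\tfrac{2\pi}k\mathbb Z)\big)\times\R\times\R,\qquad|s|<s_0,
\]
equal to $(0,0,\gamma_0,\mu_c)$ at $s=0$, such that
\[
\mathbf V(x,z,t)=\mathbf V_{\mu}(x)+\bar{\mathbf v}(x)+\mathbf w\big(x,z-(\mu+\gamma)t\big)
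\]
is a smooth solution of \eqref{NS} with $\mu=\mu(s)$ and with pressure periodic in $z$. For $s\ne0$ the field $\mathbf w$ is non-zero and has zero mean in $z$, and $\mu+\gamma>0$. Thus $\mathbf V$ is time-periodic and not steady.

\smallskip\noindent
{\rm(c) Reynolds number.} At the bifurcation point, $\mathsf{Re}\asymp\ep|\log\ep|$. Moreover, for every sufficiently small $\mathsf{Re}>0$ there is a direction of the stream for which the steady flow is unstable.
\end{theorem}

\begin{proof}
Part (a) is Lemma \ref{spec}. The first assertion of (c) follows from $\mu_c\asymp|\log\ep|$. For the second, take $\mu=2R_*|\log\ep|/\sqrt\pi$. Then $R\to2R_*$ as $\ep\to0$, so the flow is unstable for small $\ep$, while $\mathsf{Re}$ tends continuously to $0$. It remains to prove (b).

Following \cite{G1,G2}, we split the perturbation into its average $\bar{\mathbf v}$ and its oscillating part $\mathbf w$. For a travelling wave, the averages in $z$ and in $t$ coincide. The averaged equations are satisfied if
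\[
\bar{\mathbf v}=\mathcal S\big(\mathbf U\otimes\bar{\mathbf v}+\bar{\mathbf v}\otimes\mathbf U+\bar{\mathbf v}\otimes\bar{\mathbf v}+\overline{\mathbf w\otimes\mathbf w},\ 0\big),
\]
where we use the vector version of $\mathcal S$ for the first two components and the scalar version for the third. Since $H^1\subset L^3\cap L^4$, the average $\overline{\mathbf w\otimes\mathbf w}$ is a bounded quadratic map into $\mathcal Y$. The terms linear in $\bar{\mathbf v}$ form a triangular operator, whose diagonal has norm $O(\|u\|_{\mathcal X})$. The analytic implicit function theorem therefore gives $\bar{\mathbf v}=\bar{\mathbf v}(\mathbf w,R)=O(\|\mathbf w\|_{H^1}^2)$.

Let $\mathcal V$ be the space of real, solenoidal, periodic $H^1_0$ fields with zero mean in $z$. The remaining equations take the form
\begin{equation}\label{osc}
T(\gamma,R)\mathbf w+\Div(\bar{\mathbf v}\otimes\mathbf w+\mathbf w\otimes\bar{\mathbf v}+\mathbf w\otimes\mathbf w)=0\quad\text{in }\mathcal V',
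\end{equation}
where $T(\gamma,R)$ acts on the $m$-th Fourier mode as $T_m(imk\gamma,R)$. This operator is a compact perturbation of a coercive one. The products in \eqref{osc} lie in $L^2$. So the equation is analytic, and it commutes with translations in $z$.

By Lemma \ref{cross}, some branch of some $T_m$ enters the right half-plane at $R_c$, through a point $imk\gamma_0$. By the same lemma, for each $m$ the local determinant of $T_m(imk\gamma,R)$ does not vanish on a punctured neighborhood of $(\gamma_0,R_c)$ in $\R^2$. By the argument principle, its winding number about this point is, up to sign, the number of branches that enter the right half-plane through $imk\gamma_0$. Take the largest $m$ for which this number is non-zero, and restrict \eqref{osc} to fields of period $2\pi/(mk)$.

Lyapunov--Schmidt reduction now yields an analytic equation
\[
\mathcal G(y,\tau)=\mathcal A(\tau)y+O(|y|^2)=0,\qquad y\in\C^n,\quad\tau=(\gamma-\gamma_0)+i(R-R_c).
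\]
The map $\mathcal G$ takes values in $\C^n$ and is equivariant under a circle action with positive integer weights $j_1=1,j_2,\dots,j_n$. The matrix $\mathcal A$ has one block for each weight, and is invertible for small $\tau\ne0$. The determinant of the block of weight $1$ has winding number $N\ne0$, and those of the other blocks have winding number $0$. Replacing $\tau$ by $\bar\tau$ if necessary, we assume $N>0$.

We show that non-trivial zeros of $\mathcal G$ accumulate at $(0,0)$. This is a special case of the theory in \cite{Iz}, and the argument is short. Let $D$ be a small disc about $\tau=0$, and suppose that $\mathcal G\neq0$ on $\{|y|=\varrho\}\times D$ for a sufficiently small $\varrho$. Substitute for $y$ the vector $(Y_1^{j_1},\dots,Y_n^{j_n})$, normalized to length $\varrho$, where $|Y|=1$. Then $\mathcal G$ becomes a nowhere vanishing section of a complex vector bundle of rank $n$ over $\C P^{n-1}\times D$. On the boundary it is homotopic, through non-vanishing sections, to the section given by $\mathcal A(\tau)y$, and hence to
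\[
(\tau^NY_1,\ Y_2^{j_2},\dots,Y_n^{j_n}).
\]
The latter has exactly one zero in $\C P^{n-1}\times D$, of index $\pm Nj_2\cdots j_n\ne0$. This contradicts the homotopy invariance of the relative Euler number.

So $(0,0)$ lies in the closure of the semianalytic set $\{\mathcal G=0,\ y\ne0\}$. By the curve selection lemma \cite{Lo}, an analytic curve through $(0,0)$ lies in this set for small $s>0$, and then by analyticity for all small $s\ne0$. This gives the family in (b).

In the frame of the wave, its members are steady weak solutions of the Navier--Stokes equations. The test fields range over all periodic solenoidal fields of compact support, so the pressure is periodic. By standard regularity theory the solutions are smooth and attain their limit at infinity uniformly. Finally, $\gamma_0$ is bounded independently of $\ep$ by Lemma \ref{spec}(ii), whereas $\mu_c\ge R_0/q_\ep\to\infty$. Hence $\mu+\gamma>0$, and the proof is complete.
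\end{proof}

\begin{remark}
The waves travel at nearly the axial speed of the stream. Their wavelength is of order $d/\ep$, and the angle between the stream and the axis is of order $1/|\log\ep|$. The instability is governed by $R$, the Reynolds number of the axial wake. This is why $\mathsf{Re}$ can be small.
\end{remark}

\begin{remark}
The proof gives no numerical values for $k$ and $R_*$. Nor does it show that the critical eigenvalue is simple. Accordingly, we make no claim about the uniqueness, direction or stability of the bifurcating branch.
\end{remark}

\end{document}
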